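\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\La}{\Lambda}
\newcommand{\bdy}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\begin{abstract}
We show that the standard Weinstein ball of any dimension at least six has infinitely many nonflexible sublevel sets which are diffeomorphic to the ball. More generally, every flexible Weinstein domain with $c_1=0$ has infinitely many nonflexible sublevel sets with smoothly trivial complement. As a consequence we obtain exotic Weinstein structures on $\R^{2n}$ with vanishing symplectic cohomology.
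\end{abstract}

\title{Subflexible exotic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In dimensions six and higher, a Weinstein manifold assembled from Murphy's loose Legendrians \cite{Mu} is determined by its formal data. These are the \emph{flexible} manifolds of Cieliebak--Eliashberg \cite{CE12}. Their symplectic cohomology vanishes, and this is the usual way to certify that a manifold is not flexible. For example, the exotic Euclidean spaces of Seidel--Smith \cite{SS}, McLean \cite{Mc} and Abouzaid--Seidel \cite{AS2} all have nonzero symplectic cohomology with suitable coefficients. Murphy--Siegel \cite{MS} found that the borderline is more delicate. They proved that any flexible Weinstein manifold acquires a nonflexible sublevel set after a suitable Weinstein homotopy, and they called sublevel sets of flexible manifolds \emph{subflexible}.

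Their examples depend on extra topology. They are detected by twisting symplectic cohomology with a cohomology class which does not extend to the ambient flexible manifold, and the same is true of Siegel's bulk deformed examples \cite{Si}. When the complement of the sublevel set is smoothly trivial, every class extends, and the Viterbo transfer map forces these invariants to vanish. Lazarev--Sylvan \cite{LS} construct many exotic sublevel sets with smoothly trivial complement, but they distinguish them by wrapped Fukaya categories, which are zero inside a flexible domain. This leaves a question raised by Lazarev \cite[\S1.1]{L3}. The flexible structure is a sublevel set, with smoothly trivial complement, of every Weinstein structure in its formal class. Is it the only structure with this property? In particular, is there a subflexible exotic ball?

Our main theorem answers both questions.

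\begin{thm}\label{thm:main}
Let $W$ be a flexible Weinstein domain with $\dim W\geq 6$ and $c_1(W)=0$. There are Weinstein domains $U_1,U_2,\dots$ such that
\begin{itemize}
\item each $U_j$ is a sublevel set of $W$ after a Weinstein homotopy, and the complementary cobordism is smoothly trivial;
\item no $U_j$ is flexible, and in fact the completion $\wh{U_j}$ is not symplectomorphic to any flexible Weinstein manifold;
\item the contact manifolds $\bdy U_j$ are pairwise non-contactomorphic.
\end{itemize}
\end{thm}

Each $U_j$ is thus almost symplectomorphic to $W$. By \cite[\S3]{MS}, its symplectic cohomology vanishes, even after twisting by any closed two-form. Applying the theorem to a small ball gives the following strengthening of \cite[Theorem 1.1]{MS}, in which there is no condition on $c_1$.

\begin{coro}\label{coro:balls}
Every flexible Weinstein manifold of dimension at least six has, up to Weinstein homotopy, infinitely many pairwise inequivalent nonflexible sublevel sets diffeomorphic to the ball.
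\end{coro}

To our knowledge, no example of the following kind was previously known.

\begin{coro}\label{coro:exotic}
For each $n\geq 3$ there is a finite type Weinstein structure on $\R^{2n}$ which is not symplectomorphic to $\C^n$, but whose symplectic cohomology vanishes over every coefficient ring.
\end{coro}

Our starting point is that a Legendrian sphere can bound two inequivalent Lagrangian disks in the standard ball. Removing either disk produces a filling of the same contact manifold. We find a Legendrian $\f$ in this contact manifold such that the Fukaya category stopped at $\f$ is zero for one filling and nonzero for the other. This survives the attachment of a flexible handle which turns both fillings into balls. On the other hand, no Legendrian in the boundary of a flexible domain with $c_1=0$ can separate two fillings in this way. So we detect nonflexibility by comparing a domain with a second filling of its boundary, and the transfer map does not obstruct such a comparison. To get infinitely many examples, we count the fillings which can be separated by Legendrians and prove that this count is finite.

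Several ingredients come from earlier work. The two disks are modeled on the well-known pair of fillings of the knot $m(9_{46})$ (see \cite{Ch,Ek}), and we raise their dimension by a form of spinning. Obtaining several fillings from commuting surgeries, and using several fillings to recognize an exotic ball, are both ideas of Lazarev \cite{L3}. His fillings are told apart by their homotopy types, whereas ours are all balls. Removing a disk and then attaching a flexible handle is the method of \cite{LS}, and passing to iterated boundary connect sums is McLean's \cite{Mc}. Our neck stretching argument follows Lazarev \cite{L1} and Zhou \cite{Z}. For other recent work on the contact manifolds obtained by $(+1)$-surgery, see Avdek--Li--Zhou \cite{ALZ}.

Murphy--Siegel used their examples to disprove the conjecture of \cite{CE15} that polynomially convex domains are flexible. We show that it fails in every smooth isotopy class. Here a polynomially convex domain is compact and connected, with smooth strictly pseudoconvex boundary.

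\begin{thm}\label{thm:pc}
For $n\geq 3$, every polynomially convex domain in $\C^n$, including the ball, is smoothly isotopic to infinitely many nonflexible polynomially convex domains with pairwise non-contactomorphic boundaries.
\end{thm}

\begin{remark}
We do not know whether the hypothesis $c_1(W)=0$ can be removed from Theorem \ref{thm:main}. The domains $U_j$ are pairwise not Weinstein deformation equivalent, but we do not prove that their completions are pairwise non-symplectomorphic.
\end{remark}

In \S\ref{sec:background} we collect what we need about Weinstein handles and partially wrapped Fukaya categories. In \S\ref{sec:invariants} we define the count of fillings and prove that it is finite. The two fillings are built in \S\ref{sec:construction}, and \S\ref{sec:applications} contains the proofs of the results stated above.

\section{Background}\label{sec:background}

\subsection{Weinstein domains and regular disks}

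We follow the terminology of \cite{MS}, so flexibility is invariant under Weinstein homotopy by definition. Unless stated otherwise, domains have dimension $2n\geq 6$, and $B$ is the standard Weinstein ball. A \emph{subdomain} is a sublevel set after a Weinstein homotopy. A \emph{filling} of a contact manifold $Y$ is a Weinstein domain $X$ together with a contactomorphism $\bdy X\cong Y$. The pair $(X,Y)$ is $(n-1)$-connected. Hence $\pi_1(Y)\cong\pi_1(X)$, and a trivialization of the canonical bundle over $Y$ extends over $X$, uniquely up to homotopy.

An exact Lagrangian with Legendrian boundary is \emph{regular} if it becomes tangent to the Liouville field after a Weinstein homotopy during which it stays Lagrangian \cite{EGL}. We use the following facts.
\begin{itemize}
\item[(R1)] A filling in $B^4$ built from births, Legendrian isotopies and saddles is regular \cite{CET}.
\item[(R2)] A regular disk $D\subset X$ is, after a Weinstein homotopy, the cocore of the last critical handle \cite[Proposition 2.3]{EGL}. The cobordism formed by this handle is a standard neighborhood of $\bdy X\cup D$.
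\end{itemize}

We also need the one-handle case of Lazarev's decomposition theorem.

\begin{thm}[Lazarev]\label{thm:lazarev}
Let $H$ be the cobordism given by attaching one critical handle to a simply connected contact manifold of dimension $2n-1\geq5$. Then $H$ is Weinstein homotopic to $H'\cup C$, where $H'$ is a critical handle attached along a loose sphere and $C$ is smoothly trivial.
\end{thm}

This is \cite[Theorem 1.5]{L2} for a cobordism in place of a domain, and the proof is the same. One creates a canceling pair $h,H''$ of indices $n-1,n$ and slides $H$ over $H''$ twice, with opposite orientations. Lazarev shows that for suitable slides the new attaching sphere of $H$ is loose, though not in the complement of that of $H''$. It meets the belt sphere of $h$ algebraically zero times. By the Whitney trick and the h-principle it can be isotoped off $h$ to a loose sphere, and then attached first. What remains is $C=h\cup H''$, a simply connected h-cobordism.

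A closed contact manifold with $c_1=0$ is \emph{asymptotically dynamically convex} (ADC) if it has contact forms $\alpha_1\geq\alpha_2\geq\cdots$ and numbers $A_i\to\infty$ with the following property. Every contractible Reeb orbit $\gamma$ of $\alpha_i$ of action at most $A_i$ is nondegenerate and satisfies $|\gamma|:=\mu_{CZ}(\gamma)+n-3>0$.

\begin{thm}[Lazarev \cite{L1}, Zhou \cite{Z}]\label{thm:LZ}
If $W$ is flexible and $c_1(W)=0$, then $\bdy W$ is ADC, and every filling of $\bdy W$ has vanishing symplectic cohomology.
\end{thm}

\subsection{Partially wrapped Fukaya categories}

We work over $\K=\Z/2$ and use $\Z$-gradings. All manifolds on which we do Floer theory have $c_1=0$. For a Liouville domain $X$ and a closed Legendrian $\f\subset\bdy X$, possibly disconnected or empty, $\W(X,\f)$ denotes the split-closed triangulated envelope of the partially wrapped Fukaya category of Ganatra--Pardon--Shende \cite{GPS1,GPS2}. Quotient categories are also split-closed. The category depends on $\f$ only up to Legendrian isotopy. Each component of $\f$ has a \emph{linking disk}. This is a small Lagrangian disk in the cylindrical end, lying over a Darboux ball, which meets the cylinder over $\f$ transversely once and whose boundary is a Legendrian unknot.

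The following results are from \cite[\S\S1--2]{GPS2}. In all of them $X$ is Weinstein.
\begin{itemize}
\item[(W1)] \emph{Generation.} The cocores of $X$ and the linking disks of $\f$ generate $\W(X,\f)$.

\item[(W2)] \emph{Stop removal.} $\W(X,\f)$ is the quotient of $\W(X,\f\sqcup\g)$ by the linking disks of $\g$. In particular, if $\W(X)=0$ then the linking disks of $\f$ split-generate $\W(X,\f)$.

\item[(W3)] \emph{Gluing.} Subcritical handles attached away from $\f$ do not change $\W(X,\f)$, so boundary connect sums give direct sums. If $X^+$ is obtained by attaching critical handles along a link $\Gamma$ disjoint from $\f$, then $\W(X^+,\f)$ is the homotopy pushout of
\[
\W(X,\f\sqcup\Gamma)\longleftarrow\bigoplus\W(T^*S^{n-1})\longrightarrow\bigoplus\W(T^*D^n).
\]
The sums are over the components of $\Gamma$. The cotangent fibers of $T^*S^{n-1}$ map to the linking disks of $\Gamma$, and then to the new cocores. Also $\W(T^*D^n)\simeq\W(B,\text{unknot})\simeq\Perf\K$, generated by the cotangent fiber.

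\item[(W4)] \emph{Wrapping into the stop.} Let $K$ be a Lagrangian whose boundary is a component of $\f$, and let $K^-$ be a small negative Reeb pushoff. Pushing $K^-$ back towards $K$ is a cofinal wrapping, so $\Hom^*(K^-,L)\cong HF^*(K,L)$ for each Lagrangian $L$ in $\W(X,\f)$.

\item[(W5)] \emph{Thimbles.} $\W(X)$ is a quotient of the envelope of a directed $A_\infty$ category with finitely many objects and finite dimensional morphism spaces. The objects are the thimbles of a Lefschetz presentation, which exists by \cite{GP}.
\end{itemize}
By (W1), the vanishing of $\W(X,\f)$ does not depend on the grading. If $C$ is a Weinstein cobordism attached away from $\f$, then (W2) and (W3) give
\begin{equation}\label{eq:viterbo}
\W(X,\f)\simeq\W(X\cup C,\f)/\langle\text{cocores of the critical handles of }C\rangle .
\end{equation}
Here $\f$ is carried through $C$ by the Liouville flow. Recall also that $SH(X)=0$ implies $\W(X)=0$. Hence $\W(X)=0$ for flexible domains, and by \eqref{eq:viterbo} for their subdomains.

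The next lemma is well known. We include a proof since we need it in the presence of a stop.

\begin{lemma}\label{lem:loose}
Suppose the sphere $\Gamma\subset\bdy X$ is loose in the complement of $\f$, and let $X^+$ be the result of attaching a handle along $\Gamma$. Then $\W(X^+,\f)\simeq\W(X,\f)$.
\end{lemma}

\begin{proof}
By (W3) and \eqref{eq:viterbo}, it suffices to show that a linking disk $L$ of $\Gamma$ is zero in $\W(X,\f\sqcup\Gamma)$. Choose a Darboux chart disjoint from $\f$ and from a loose chart of $\Gamma$. Take $L$ so small that a Reeb translation within this chart displaces it from itself. Let $T$ be the trace of $\mu=\bdy L$ under the translation.

Generically $\Gamma$ meets $T$ in finitely many points, lying on distinct Reeb segments which do not return to $\mu$. Push $\Gamma$ along these segments past the far end of $T$. This is a smooth isotopy in the complement of $\mu\cup\f$, and it ends at a sphere disjoint from $T$. By the existence h-principle \cite{Mu}, the resulting formal Legendrian is formally isotopic, in the complement of $T\cup\f$, to a loose Legendrian $\Gamma'$. By the uniqueness h-principle, $\Gamma$ and $\Gamma'$ are Legendrian isotopic in the complement of $\mu\cup\f$.

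We may therefore replace $\Gamma$ by $\Gamma'$ without moving $L$. The translation is now a wrapping $L\rightsquigarrow L^w$ which avoids the stop. The unit of $L$ is the image of a class in $HF(L^w,L)=0$.
\end{proof}

\section{Holomorphic curve invariants of fillings}\label{sec:invariants}

\begin{definition}
Let $Y$ be a closed contact manifold with $c_1=0$. A closed Legendrian $\f\subset Y$ \emph{separates} two fillings $U,U'$ if exactly one of $\W(U,\f)$ and $\W(U',\f)$ is zero. Let $N(Y)\in\Z_{\geq0}\cup\{\infty\}$ be the supremum of the sizes of finite families of fillings in which each pair is separated by some Legendrian.
\end{definition}

By definition, $N(Y)$ is a contactomorphism invariant. The aim of this section is the following.

\begin{thm}\label{thm:finite}
Let $W$ be flexible with $c_1(W)=0$. If there is a Weinstein cobordism from $Y$ to $\bdy W$, then $N(Y)<\infty$.
\end{thm}

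We first show that linking disks cannot see through an ADC hypersurface.

\begin{prop}\label{prop:neck}
Let $X,X'$ be Liouville manifolds with trivialized canonical bundles, and let $X_0\subset X$ and $X_0'\subset X'$ be Liouville subdomains. Suppose $X\setminus\Int X_0$ is identified with $X'\setminus\Int X_0'$, compatibly with the Liouville forms and trivializations. Assume that $\Sigma=\bdy X_0=\bdy X_0'$ is ADC and that $\pi_1(\Sigma)$ injects into $\pi_1(X_0)$ and $\pi_1(X_0')$. Then for any closed Legendrian $\g$ at infinity, the full subcategories of $\W(X,\g)$ and $\W(X',\g)$ on the linking disks are quasi-isomorphic by a functor which is the identity on objects.
\end{prop}

\begin{proof}
\emph{Step 1: directed categories.}
Place the linking disks $L_a$ outside $X_0$. Choose generic cofinal wrappings $L_a^0\rightsquigarrow L_a^1\rightsquigarrow\cdots$ which stay outside $X_0$. Take the steps so small that, in both $X$ and $X'$,
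\[
HF^*(L_a^{i+1},L_a^i)\cong H^*(L_a)=\K .
\]
The continuation element is then the only nonzero class in this group.

Let $\OO$ be the directed $A_\infty$ category with objects $L_a^i$, in which $\hom(L_a^i,L_b^j)$ is the Floer complex in $X$ for $i>j$. The remaining morphisms are multiples of strict units. By the construction in \cite[\S3]{GPS1} and \cite[\S2]{GPS2}, the subcategory on the linking disks is the localization of $\OO$ at the continuation elements. Define $\OO'$ in the same way using $X'$. It suffices to find a quasi-isomorphism $\OO\to\OO'$ which is the identity on objects, since it will automatically preserve the continuation elements. Let $\OO_p$ and $\OO'_p$ be the finite subcategories on the objects with $i\leq p$.

\emph{Step 2: $\OO_p$ and $\OO'_p$ are quasi-isomorphic.}
By exactness, the area of a polygon contributing to either category is determined by its corners. These areas are therefore bounded by a constant $A$, independently of the almost complex structures. The Liouville flow embeds the negative half of the symplectization of $\Sigma$ in both $X_0$ and $X_0'$. By the ADC condition, this region contains a contact hypersurface $\Sigma_A$ on which all contractible orbits of action at most $A$ are nondegenerate and have $|\gamma|>0$.

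Stretch the neck along $\Sigma_A$. Above the lower end of the neck, use the same almost complex structures in $X$ and $X'$. Take them to be domain dependent and generic outside $X_0$, and independent of the domain on the neck.

We claim that for a long enough neck, no polygon of virtual dimension zero reaches the lower end of the neck. Otherwise SFT compactness \cite{BEHWZ} gives a limit building whose top level has at least one negative puncture, asymptotic to an orbit of action at most $A$. By Stokes' theorem, every nonconstant component of the top level has corners on the Lagrangians. The top level is therefore a possibly broken polygon with interior negative punctures $\gamma_1,\dots,\gamma_l$, where $l\geq1$.

Since the original domains are disks, each $\gamma_j$ is capped off by the lower levels. So $\gamma_j$ is contractible in $X_0$ or $X_0'$, and hence in $\Sigma$. A puncture at $\gamma_j$ lowers the virtual dimension by $|\gamma_j|$, and breaking only lowers it further. Thus the virtual dimensions of the top components sum to at most $-\sum_j|\gamma_j|<0$. But each of these components passes through the region where the almost complex structures are generic, so each is regular. This contradiction proves the claim.

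For such a neck, the polygons counted in $X$ and in $X'$ are the same. A directed Fukaya category is independent of the almost complex structures, up to a quasi-isomorphism fixing the objects \cite{Se}. So for the original choices there is a strictly unital quasi-isomorphism $\OO_p\to\OO_p'$ which is the identity on objects.

\emph{Step 3: passing to the limit.}
Let $Q_p$ be the set of all such quasi-isomorphisms. By directedness, an element of $Q_p$ consists of finitely many multilinear maps between fixed finite dimensional $\Z/2$-vector spaces. Hence $Q_p$ is finite, and it is nonempty by Step 2. Restriction makes the sets $Q_p$ into an inverse system. An inverse limit of nonempty finite sets is nonempty, and any element of the limit is a quasi-isomorphism $\OO\to\OO'$.
\end{proof}

\begin{coro}\label{coro:indep}
Let $W$ be flexible with $c_1(W)=0$, and let $X$ be any filling of $\bdy W$. For each closed Legendrian $\g\subset\bdy W$ there is an equivalence $\W(X,\g)\simeq\W(W,\g)$ which matches the graded linking disks.
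\end{coro}

\begin{proof}
By Theorem \ref{thm:LZ} and (W2), the linking disks split-generate both categories. Now apply Proposition \ref{prop:neck}.
\end{proof}

\begin{remark}
For $W=B$ the corollary needs no neck stretching. One can isotope $\g$ into a small Darboux ball, which exhibits $(X,\g)$ as the boundary connect sum of $X$ with $(B,\g)$. Then (W3) gives $\W(X,\g)\simeq\W(X)\oplus\W(B,\g)$, and $\W(X)=0$.
\end{remark}

Next we bound the number of objects which could represent a disk filling of a given Legendrian.

\begin{lemma}\label{lem:rankone}
Let $W$ be a Weinstein domain with $\W(W)=0$, and let $\La\subset\bdy W$ be a link of Legendrian spheres with graded linking disks $L_1,\dots,L_r$. Up to isomorphism, there are only finitely many $P\in\W(W,\La)$ such that each $\Hom^*(P,L_i)$ is either zero or $\K$ in degree zero.
\end{lemma}

\begin{proof}
By the Yoneda lemma, $P$ is determined by the module $M=\hom(P,-)$. Let $W^+$ be obtained by attaching handles along $\La$. The grading extends over $W^+$ because $n\geq3$.

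We first extend $M$ to $\W(W^+)$. The category $\W(T^*S^{n-1})$ is generated by a fiber, whose endomorphism algebra is $C_{-*}(\Omega S^{n-1})$ \cite{Ab1,Ab2}. This algebra is nonpositively graded and has $H^0=\K$. So up to quasi-isomorphism it has only one module whose cohomology is $\K$ in degree zero. Hence the pullback of $M$ to each copy of $\W(T^*S^{n-1})$ is also the pullback of a module over $\W(T^*D^n)$. By the pushout formula (W3), $M$ is the restriction of a module $M^+$ over $\W(W^+)$.

By (W2) and (W3), the images of the $L_i$ split-generate $\W(W^+)$. Let $\mathcal T$ be the directed category given by (W5) for $W^+$. The image of each thimble $T\in\mathcal T$ is a summand of a fixed twisted complex on the $L_i$. Therefore the total dimension of $H^*M^+(T)$, and the range of degrees in which it is nonzero, are bounded independently of $P$.

Pullback along a quotient functor is fully faithful on modules, so $M^+$ is determined by its pullback to $\mathcal T$. That pullback has a minimal model on its cohomology. Since $\mathcal T$ is finite and directed, such a model is described by a bounded number of structure constants in $\Z/2$. Hence there are finitely many possibilities for $M^+$, and so for $P$.
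\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $C$ be the cobordism. After a homotopy, its critical handles are attached last and simultaneously. Their cocores $K_1,\dots,K_r$ are then disjoint disks, whose boundaries form a Legendrian link $\La\subset\bdy W$. Fix a grading of $W$ and of the linking disks $L_1,\dots,L_r$ of $\La$. Let $R$ be the number of objects in Lemma \ref{lem:rankone}. We will show that $N(Y)\leq R^r$.

Consider a finite family of fillings of $Y$ which are pairwise separated by Legendrians from a finite list $\f_1,\dots,\f_q$. After a small isotopy, the $\f_a$ are disjoint from each other and from the descending manifolds of $C$. The Liouville flow carries their union $\f$ into $\bdy W\setminus\La$.

For each filling $U$ in the family, $U\cup C$ is a filling of $\bdy W$. Corollary \ref{coro:indep} gives an equivalence
\[
\Phi_U:\W(U\cup C,\La\sqcup\f)\longrightarrow\mathcal B:=\W(W,\La\sqcup\f)
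\]
matching the linking disks. Put $P_{U,j}=\Phi_U(K_j^-)$. The disk $K_j$ meets $L_j$ once, and it misses the other $L_i$ and the linking disks of $\f$. By (W4), for a suitable grading of $K_j$,
\begin{itemize}
\item $\Hom^*(P_{U,j},L_i)$ is $\K$ in degree zero if $i=j$, and is zero otherwise;
\item $\Hom^*(P_{U,j},L)=0$ for every linking disk $L$ of $\f$.
\end{itemize}
By (W2), the functor $\mathcal B\to\W(W,\La)$ is the quotient by the linking disks of $\f$. The second property says that $P_{U,j}$ is left orthogonal to these, so morphisms out of $P_{U,j}$ are unchanged by the quotient. Thus $P_{U,j}$ is determined up to isomorphism by its image in $\W(W,\La)$. By the first property, this image is one of the $R$ objects of Lemma \ref{lem:rankone}. So the tuple $(P_{U,1},\dots,P_{U,r})$ takes at most $R^r$ values up to isomorphism.

Finally, $K_j^-\cong K_j$ once the stop $\La$ is removed. By \eqref{eq:viterbo} and (W2),
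\[
\W(U,\f_a)\simeq\mathcal B\big/\big\langle P_{U,1},\dots,P_{U,r},\ \text{linking disks of }\La\text{ and of }\f\setminus\f_a\big\rangle .
\]
Two fillings with the same tuple are therefore not separated by any $\f_a$. Hence the family has at most $R^r$ members.
\end{proof}

\section{Two fillings of a contact sphere}\label{sec:construction}

\subsection{A model in dimension four}

Let $\Theta\subset S^3$ be a Legendrian link. Let $\Delta$ be a Legendrian arc which meets $\Theta$ exactly at its endpoints and is not tangent to it there. Ambient surgery produces a Legendrian link $\Theta(\Delta)$, the band sum along $\Delta$, together with an exact Lagrangian saddle cobordism from $\Theta$ to $\Theta(\Delta)$ \cite{DR,EHK}. The construction can be confined to any neighborhood of $\Delta$. On the saddle, the Liouville form has a primitive which vanishes on the whole negative end.

\begin{construction}\label{con:model}
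Draw the standard two-component Legendrian unlink with one component above the other in the front. Pinch together the two strands which face each other, creating two opposite cusps. The result is a knot $\Theta$. If $\Delta_0$ is the horizontal arc joining the new cusps, then $\Theta(\Delta_0)$ is the standard unlink again.

Any isotopy of the circle $\Theta$ extends to a contact isotopy of $S^3$ preserving $\Theta$. Use one to carry $\Delta_0$ to an arc $\Delta_1$ whose endpoints alternate with those of $\Delta_0$ around $\Theta$. After a perturbation supported away from $\Theta$, the two arcs are disjoint. The link $\Theta(\Delta_1)$ is also a standard unlink.

Perform the surgeries in disjoint thin neighborhoods $\nu_i$ of the arcs $\Delta_i$, so that they commute. For $i=0,1$, let $F_i\subset B^4$ be a pair of disjoint standard disks filling $\Theta(\Delta_i)$. Let $G_i\subset\C^2$ be $F_i$ followed by the saddle along $\Delta_{1-i}$.
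\end{construction}

Both $G_0$ and $G_1$ fill the same Legendrian $\Theta(\Delta_0)(\Delta_1)$. Because the endpoints alternate, the arc $\Delta_{1-i}$ joins the two components of $\Theta(\Delta_i)$. So $G_i$ consists of two disks joined by a band, and is itself a disk. It is regular by (R1).

\subsection{The disks in higher dimensions}

\begin{prop}\label{prop:disks}
For $n\geq3$ there are regular Lagrangian disks $D_0,D_1\subset B^{2n}$ and a standard Legendrian unknot $\f\subset\bdy B$ disjoint from their boundaries, such that
\begin{itemize}
\item $D_0$ and $D_1$ coincide near $\bdy B$ and are diffeomorphic relative to a neighborhood of the boundary;
\item $D_0\cong0$ and $D_1\not\cong0$ in $\W(B,\f)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $S=S^{n-2}$. Give $T^*S$ the usual Weinstein structure which is tangent to the zero section and has two critical points. The contact manifold $S^3\times T^*S$ is an open subset of the ideal boundary of $\C^2\times T^*S$. Let $s$ be the coordinate on its symplectization, with $s=0$ over the unit sphere.

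\emph{The unknot.}
Choose a Darboux ball $Q\subset S^3\times T^*S$ around an interior point of the Legendrian $\Delta_1\times S$. Take it disjoint from $(\Theta\cup\Delta_0)\times S$. Let $E\subset\{s>0\}\times Q$ be a linking disk of $\Delta_1\times S$, and let $\f=\bdy E$. Choose $a>0$ such that $E$ is cylindrical for $s\geq a$. Now carry out Construction \ref{con:model} with the saddles in $\{s>a\}$, and with the $\nu_i$ so thin that
\begin{equation}\label{eq:thin}
(\nu_0\times S)\cap Q=\varnothing,\qquad(\nu_1\times S)\cap\f=\varnothing .
\end{equation}

\emph{The disks.}
The Lagrangians $G_i\times S$ are regular in a large sublevel set $\Omega\subset\C^2\times T^*S$. To see this, multiply the homotopy which makes $G_i$ tangent by the fixed structure on $T^*S$. Choose $x\in\bdy G_i$ outside $\nu_0\cup\nu_1$. Attach a Weinstein $(n-1)$-handle to $\Omega$ along the isotropic sphere $\{x\}\times S$, with the framing given by the tangent line of $\bdy G_i$. The Lagrangian $G_i\times S$ extends over this handle by a coupled handle $D^{n-1}\times D^1$, which is tangent to the Liouville field \cite[\S2]{EGL}. Call the result $D_i$. It is regular.

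The domain $\Omega$ has one $0$-handle and one $(n-2)$-handle, and $\{x\}\times S$ meets the belt sphere of the latter transversely once. So the handles cancel, and the new domain is the standard ball $B$. The same cancellation shows that $D_i$ is a disk. A diffeomorphism $G_0\to G_1$ relative to the boundary induces one $D_0\to D_1$. The handle is attached away from $Q$, so $\f$ is a standard unknot in $\bdy B$.

\emph{Floer cohomology with $D_0$.}
In $\{0\leq s\leq a\}$, the disk $D_0$ is the cylinder over $\Theta(\Delta_0)\times S$, which misses $Q$ by \eqref{eq:thin}. For $s\geq a$, the disk $E$ is the cylinder over $\f$, and this misses $D_0$, again by \eqref{eq:thin}. Thus $E\cap D_0=\varnothing$ and $HF(E,D_0)=0$.

\emph{Floer cohomology with $D_1$.}
Let $\Omega_a\subset\Omega$ be obtained by rounding the corners of the product of $\{s\leq a\}\subset\C^2$ with a large disk bundle in $T^*S$. Outside $\Omega_a$, the Lagrangians $E$ and $D_1$ are disjoint. On the part of each lying outside $\Omega_a$, the Liouville form has a primitive which vanishes along $\bdy\Omega_a$. By the integrated maximum principle \cite[Lemma 7.2]{AS1}, all Floer strips stay in $\Omega_a$. Inside $\Omega_a$ we have $D_1=F_1\times S$. Writing $F_1=F'\sqcup F''$, we obtain
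\[
HF(E,D_1)\cong HF(E,F'\times S)\oplus HF(E,F''\times S).
\]
The surgery along $\Delta_1$ disconnects $\Theta$, so the two edges of the band belong to different components of $\Theta(\Delta_1)$. Each edge runs along $\Delta_1$ inside $\nu_1$. Since $E$ meets the cylinder over $\Delta_1\times S$ once and $\f$ misses $\nu_1\times S$, the disk $E$ meets each of $F'\times S$ and $F''\times S$ in an odd number of points. Both summands are therefore nonzero.

By (W4), in $\W(B,\f)$ we have $\Hom^*(E^-,D_1)\neq0$ and $\Hom^*(E^-,D_0)=0$. The first statement shows that $D_1$ and $E^-$ are nonzero. Since $\W(B,\f)\simeq\Perf\K$, the second then shows that $D_0$ is zero.
\end{proof}

\subsection{From disks to fillings}

\begin{thm}\label{thm:pair}
For $n\geq3$ there are a contact manifold $Y$, two fillings $V_0,V_1$ of $Y$, a Legendrian sphere $\f\subset Y$, and a smoothly trivial Weinstein cobordism $C$ with negative end $Y$, such that
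\begin{itemize}
\item $V_0\cup C$ and $V_1\cup C$ are both deformation equivalent to $B^{2n}$;
\item $\W(V_0,\f)\neq0$ and $\W(V_1,\f)=0$.
\end{itemize}
In particular, $V_0$ and $V_1$ are diffeomorphic to the ball, and $\W(V_0)=\W(V_1)=0$.
\end{thm}

\begin{proof}
Take $D_0,D_1,\f$ from Proposition \ref{prop:disks}. By (R2) we can write $B=W_i\cup H_i$, where $H_i$ is a critical handle with cocore $D_i$. The diffeomorphism $D_0\to D_1$ identifies standard neighborhoods of $\bdy B\cup D_0$ and $\bdy B\cup D_1$, by a map which is the identity near $\bdy B$. So we may regard $H_0$ and $H_1$ as the same cobordism $H$. Then $W_0$ and $W_1$ are fillings of its negative end $Y'$, which is the contact $(+1)$-surgery on $\bdy D_i$. It is simply connected because $n\geq3$. Since $\f$ is disjoint from $\bdy D_i$, it defines a single Legendrian in $Y'$. By \eqref{eq:viterbo},
\[
\W(W_i,\f)\simeq\W(B,\f)/\langle D_i\rangle .
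\]
Every nonzero object split-generates $\W(B,\f)\simeq\Perf\K$. Hence $\W(W_0,\f)\simeq\Perf\K$ and $\W(W_1,\f)=0$.

Now use Theorem \ref{thm:lazarev} to write $H$ as $H'\cup C$, and put $V_i=W_i\cup H'$. These are fillings of the same contact manifold $Y$, and $V_i\cup C$ is deformation equivalent to $B$.

The attaching sphere $\Gamma\subset Y'$ of $H'$ has a loose chart. This chart is a Darboux ball, so a Legendrian isotopy moves $\f$ off it, and a further perturbation makes $\f$ disjoint from $\Gamma$. These isotopies do not affect $\W(W_i,\f)$. Now $\Gamma$ is loose in the complement of $\f$, and Lemma \ref{lem:loose} gives $\W(V_i,\f)\simeq\W(W_i,\f)$.
\end{proof}

\section{Applications}\label{sec:applications}

We prove Theorem \ref{thm:main} in a slightly more general form, which we will also use for polynomially convex domains.

\begin{thm}\label{thm:general}
The conclusions of Theorem \ref{thm:main} hold whenever $W$ is a connected subdomain of a flexible domain $W'$ with $c_1(W')=0$.
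\end{thm}

\begin{proof}
Take $Y,V_0,V_1,\f,C$ from Theorem \ref{thm:pair}. For $m\geq1$ and $I=(i_1,\dots,i_m)\in\{0,1\}^m$, put
\[
U_I=W\natural V_{i_1}\natural\cdots\natural V_{i_m}.
\]
Attach the $1$-handles at points which do not depend on $I$, away from the copies of $\f$ and from the attaching regions of $C$. All the $U_I$ are then fillings of one contact manifold $Y_m$. Write $U^{(m)}=U_{(0,\dots,0)}$.

\emph{Sublevel sets.}
Attaching a copy of $C$ to each of the last $m$ summands turns $U^{(m)}$ into $W\natural B\natural\cdots\natural B$, which is deformation equivalent to $W$. So $U^{(m)}$ is a subdomain of $W$. The complement is smoothly trivial because $C$ is.

\emph{The boundaries.}
Let $\f_j\subset Y_m$ be the copy of $\f$ in the $j$th of these summands. Since $\W(W)$, $\W(V_0)$ and $\W(V_1)$ are zero, (W3) gives $\W(U_I)=0$ and
\begin{equation}\label{eq:sum}
\W(U_I,\f_j)\simeq\W(V_{i_j},\f),
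\end{equation}
which is nonzero exactly when $i_j=0$. Thus any two of the fillings $U_I$ are separated by some $\f_j$. On the other hand, there is a Weinstein cobordism from $Y_m$ to $\bdy W'$. By Theorem \ref{thm:finite},
\[
2^m\leq N(Y_m)<\infty .
\]
So $N(Y_m)$ takes infinitely many values, and a subsequence of the $Y_m$ is pairwise non-contactomorphic. The corresponding domains $U^{(m)}$ are the required $U_1,U_2,\dots$.

\emph{Nonflexibility.}
Let $X$ be the completion of $U^{(m)}$, with Liouville form $\lambda$. Suppose that $X$ is symplectomorphic to a flexible Weinstein manifold. By \cite[Lemma 11.2]{CE12} we may take the symplectomorphism to be exact, so that the flexible Liouville form pulls back to $\lambda+dg$.

Let $X_0\subset X$ be the preimage of a sublevel set of the flexible manifold, so large that it contains all critical points and has $U^{(m)}$ in its interior. Let $\beta$ be a compactly supported function which equals $1$ near $\Sigma=\bdy X_0$ and vanishes near $U^{(m)}$. Replace $\lambda$ by $\lambda+d(\beta g)$. This does not change the partially wrapped categories, and it makes $X_0$ a Liouville subdomain. Its boundary $\Sigma$ is ADC by Theorem \ref{thm:LZ}, and $\pi_1(\Sigma)\cong\pi_1(X_0)$.

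Now cut out the first summand $V_0$ and glue in $V_1$. This turns $X_0\subset X$ into $X_0'\subset X'$, where $X'$ is the completion of $U_{(1,0,\dots,0)}$ with the same modification of its Liouville form. We have exchanged one ball for another, so $\pi_1(\Sigma)\cong\pi_1(X_0')$ and the trivialization of the canonical bundle extends over $X'$.

By Proposition \ref{prop:neck}, the linking disk of $\f_1$ is zero in $\W(X,\f_1)$ if and only if it is zero in $\W(X',\f_1)$. This disk split-generates both categories by (W2). But by \eqref{eq:sum} the first category is nonzero and the second is zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollaries \ref{coro:balls} and \ref{coro:exotic}]
Theorem \ref{thm:main} is the case $W=W'$ of Theorem \ref{thm:general}. Every Weinstein manifold has $B$ as a subdomain, and a Weinstein homotopy of a sublevel set extends to the ambient manifold. So the case $W=B$ gives Corollary \ref{coro:balls}.

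For Corollary \ref{coro:exotic}, take the completion of any $U_j\subset B$. It is diffeomorphic to $\R^{2n}$ and is not symplectomorphic to $\C^n$. Its symplectic cohomology over any ring receives a unital map from $SH(B)=0$, and so vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pc}]
By \cite[Criterion 3.2]{CE15}, the polynomially convex domains are exactly the regular sublevel sets of exhausting $i$-convex functions on $\C^n$. Let $K$ be such a domain. Its function can be chosen Morse, and equal to a positive multiple of $|z|^2$ plus a constant near infinity. Hence $K$ is a subdomain of $B$.

Theorem \ref{thm:general} gives nonflexible subdomains $U_j\subset K$ which are smoothly isotopic to $K$ and have pairwise non-contactomorphic boundaries. For each $j$, extend the Weinstein homotopy from $K$ to $\C^n$. By \cite[Theorem 1.1(b)]{CE12}, after a diffeotopy of $\C^n$ and a target reparametrization, the final Morse function becomes $i$-convex, and the Weinstein structure it defines is homotopic to the final one with the function fixed. The image of $U_j$ under this diffeotopy is then a polynomially convex domain which is deformation equivalent to $U_j$ and smoothly isotopic to $K$.
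\end{proof}

\end{document}
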